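\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}

\title[Kubota's inequality and short maps]
{Mean projections and hypersurfaces with positive Newton transformation}
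\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C42, 52A39; Secondary 53C65, 35J60}
\keywords{Newton transformation, $k$-convexity, Kubota's formula,
intrinsic volume, Lipschitz map}

\begin{document}
\begin{abstract}
We prove that the total $k$-th mean curvature of a closed $k$-convex
hypersurface immersed in $\R^{n+1}$ bounds the mean volume of its
$(n-k)$-dimensional projections, with the constant of Kubota's formula
for convex bodies. The bound holds for every $1$-Lipschitz image of
the hypersurface, and it has a version in arbitrary codimension with
no convexity assumption. The same comparison theorem shows that no
intrinsic volume increases when a convex body is mapped onto a convex
body by a $1$-Lipschitz map. The proof encloses cones in star-shaped
hypersurfaces with positive Newton transformation.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

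For a smooth convex body $K\subset\R^{n+1}$, Kubota's formula
\cite[Section~5.3]{Schneider} reads
\begin{equation}\label{eq:kubota}
 \int_{\partial K}\sigma_k\,d\mu=|S^k|\,W_{n-k}(K).
\end{equation}
Here $\sigma_k$ is the $k$-th elementary symmetric function of the
principal curvatures, and $W_j$ is the mean volume of the
$j$-dimensional orthogonal projections, normalized as in
\eqref{eq:W} below. The right side makes sense for any compact set.
The natural class for the left side consists of the \emph{$k$-convex}
hypersurfaces, those with $\sigma_1,\ldots,\sigma_k\ge0$.

\begin{question}\label{q:kubota}
Does \eqref{eq:kubota} survive as a lower bound for $\int\sigma_k$ on
every closed $k$-convex hypersurface?
\end{question}

For $k=0$ this is the Cauchy--Crofton formula. For $k\ge1$, integral
geometry expresses $\int\sigma_k$ through the Euler characteristics of
plane sections, and a section with holes may count zero or less.
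Topping \cite{Topping} overcame this for embedded surfaces in $\R^3$
by passing to a mean-convex hull, and thereby proved his diameter
conjecture in the embedded case. Miura \cite{Miura} treated immersed
surfaces in $\R^3$. Topping's estimate is used in the proofs of
Minkowski's inequality for mean-convex surfaces by Fogagnolo and
Mazzieri \cite{FM} and by Luo and Wei \cite{LuoWei}. Li and Li
\cite{LiLi1,LiLi2} proved that inequality by a different method, whose
comparison of support functions also applies to embedded spheres with
$k=n-1$. Quermassintegral inequalities for general $k$ were obtained
by Guan and Li \cite{GuanLi} for star-shaped domains, and by Chang and
Wang \cite{ChangWang}, with nonsharp constants, for $(k+1)$-convex
ones.

We answer Question~\ref{q:kubota} for all $n$ and $k$, with no
assumption on topology or embeddedness. A map defined on a subset of
Euclidean space is called \emph{short} if it is $1$-Lipschitz for the
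Euclidean distances.

\begin{theorem}\label{thm:kubota}
Let $F:M^n\to\R^{n+1}$ be a closed cooriented $k$-convex immersion,
$1\le k\le n-1$. Then
$$
 \int_M\sigma_k\,d\mu\ge|S^k|\,W_{n-k}\bigl(f(F(M))\bigr)
$$
for every short map $f:F(M)\to\R^d$.
\end{theorem}

Equality holds when $F$ parametrizes the boundary of a convex body and
$f$ is the identity. In particular, a $k$-convex hypersurface enclosing
a smooth convex body $K$ has
$\int_M\sigma_k\ge\int_{\partial K}\sigma_k$.
Theorem~\ref{thm:codim} removes the restrictions on curvature and
codimension. For $k=2$ and $n\ge3$ it says that every closed immersed
hypersurface satisfies
$$
 \int_M\max\{\Scal,0\}\,d\mu\ge8\pi\,W_{n-2}\bigl(f(F(M))\bigr).
$$

The freedom to apply a short map gives new information even for convex
bodies. Write $V_j$ for the $j$-th intrinsic volume.

\begin{theorem}\label{thm:contraction}
Let $K\subset\R^N$ be compact and convex, and let $f:K\to\R^d$ be
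short. Then $W_j(f(K))\le V_j(K)$ for $1\le j\le N$. In particular,
every compact convex set $L\subset f(K)$ satisfies
$$
 V_j(L)\le V_j(K),\qquad 1\le j\le N.
$$
\end{theorem}

For $j=1$ this follows from the Sudakov--Fernique comparison for mean
width \cite{Sudakov}; see also Alexander \cite{Alexander}. The case
$j=N$ is elementary. Paouris and Pivovarov \cite{PP} proved the
inequality for all $j$ when $f$ is linear, and Mourtada
\cite{Mourtada} proved the nonlinear comparison for the Wills
functional $\sum_jV_j$. We know of no earlier proof for nonlinear maps
and an individual index $1<j<N$.

Both theorems come from one comparison theorem, for which we need some
notation. The shape operator is $A=D\nu$, with $\nu$ the outward
normal when the hypersurface bounds a domain. Let $\Gamma_m$ be the
cone of symmetric matrices with $\sigma_1,\ldots,\sigma_m>0$. Put
$\sigma_m^+=\sigma_m$ on $\Gamma_m$ and $\sigma_m^+=0$ elsewhere. For a
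compact smooth domain $\Omega\subset\R^D$ and $\ell=D-1-j$, set
$$
 V_j(\Omega)=\frac1{|S^\ell|}\int_{\partial\Omega}\sigma_\ell\,d\mu,
 \qquad
 V_j^+(\Omega)=\frac1{|S^\ell|}\int_{\partial\Omega}\sigma_\ell^+\,d\mu.
$$
For a bounded $\sigma$-compact set $X\subset\R^D$, set
\begin{equation}\label{eq:W}
 W_j(X)=\frac{\E\Vol_j(\Xi X)}{\E|\det\Xi_j|},
\end{equation}
where $\Xi$ and $\Xi_j$ are standard Gaussian matrices of sizes
$j\times D$ and $j\times j$. This number does not depend on the ambient
dimension. For $j\le D$ it is the mean volume of the orthogonal
projections of $X$ to $j$-planes, scaled to equal one on the unit
$j$-cube. On convex bodies it equals $V_j$ \cite{Tsirelson}.

\begin{theorem}\label{thm:comparison}
Let $X\subset\R^N$ be compact, let $f:X\to\R^d$ be short, and let
$1\le j\le\min\{d,N+d-2\}$. If $\Omega\subset\R^{N+d}$ is a compact
smooth domain whose interior contains $X\times\{0\}$, then
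$$
 W_j(f(X))\le V_j^+(\Omega).
$$
\end{theorem}

Our starting point was the work of You and Zhang \cite{YouZhang} on
Yau's constant scalar curvature problem. They show that a closed
hypersurface with positive first Newton transformation can be filled
from the inside. We work on the outside, and there positivity of a
Newton transformation can be produced instead of assumed. As in
\cite{Topping}, the given set is replaced by a larger one without
increasing the curvature integral.

A thin cone over $\Omega$ is star-shaped, whatever the topology of
$\Omega$. A theorem of Caffarelli, Nirenberg and Spruck \cite{CNS4}
then encloses it in a smooth hypersurface with
$A\in\Gamma_{\ell+1}$, and Minkowski's formula controls
$\int\sigma_\ell$ on this enclosure. Its Newton transformation
$P_\ell$ is positive, so the least cost of an enclosure decreases along
contracting flows. This handles short maps and single projections. To
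reach the sharp constant for the mean of the projections, we deform by
a Brownian motion on the general linear group.

We do not prove the Alexandrov--Fenchel inequalities for general
$k$-convex domains, or Minkowski's inequality for mean-convex
hypersurfaces of dimension at least three. Projections do not see the
area that is lost on passing to an enclosure, and our method does not
recover it.

Section~\ref{sec:enclosures} constructs the enclosures, and
Section~\ref{sec:projections} bounds their projections.
Theorem~\ref{thm:comparison} is proved in Section~\ref{sec:cones}.
Section~\ref{sec:applications} deduces Theorems~\ref{thm:kubota}
and~\ref{thm:contraction}.

\section{Enclosures and contracting flows}\label{sec:enclosures}

In Sections~\ref{sec:enclosures}--\ref{sec:cones} we fix integers
$$
 1\le\ell\le D-2,\qquad J=D-\ell,\qquad j=J-1.
$$

\subsection{Variation formulas}

We use the following properties of $\Gamma_m$; see
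\cite[Section~1]{CNS3}. It is an open convex cone, and $\sigma_m$
vanishes on its boundary, so $\sigma_m^+$ is continuous. If
$A\in\Gamma_m$ and $A'\ge A$, then $A'\in\Gamma_m$ and
$\sigma_m(A')\ge\sigma_m(A)$. If $A\in\Gamma_{m+1}$, then its
restriction to each hyperplane lies in $\Gamma_m$. The Newton
transformation $P_m$ satisfies
$\langle P_mv,v\rangle=\sigma_m(A|_{v^\perp})$ for unit vectors $v$,
and is therefore positive definite on $\Gamma_{m+1}$.

Let a closed hypersurface of $\R^{D+1}$ move normally with speed
$\varphi$. By \cite{Reilly},
\begin{equation}\label{eq:variation}
\begin{aligned}
 \frac d{dt}\int\sigma_\ell\,d\mu
  &=(\ell+1)\int\sigma_{\ell+1}\varphi\,d\mu,\\
 \partial_t\sigma_{\ell+1}
  &=-\operatorname{div}(P_\ell\nabla\varphi)-\tr(P_\ell A^2)\varphi.
\end{aligned}
\end{equation}
Moreover $\operatorname{div}P_\ell=0$, $\tr P_\ell=J\sigma_\ell$ and
$\tr(P_\ell A)=(\ell+1)\sigma_{\ell+1}$. Integrating
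$\operatorname{div}(P_\ell Z^\top)$ for an ambient vector field $Z$
gives
\begin{equation}\label{eq:stress}
 (\ell+1)\int\sigma_{\ell+1}\langle Z,\nu\rangle\,d\mu
 =\int\langle P_\ell,DZ\rangle\,d\mu.
\end{equation}
For the position field $\xi$, with $h=\langle\xi,\nu\rangle$, this is
Minkowski's formula
\begin{equation}\label{eq:minkowski}
 J\int\sigma_\ell\,d\mu=(\ell+1)\int\sigma_{\ell+1}h\,d\mu.
\end{equation}

\begin{definition}
A \emph{star body} is a set $G=\{\gamma_G\le1\}\subset\R^{D+1}$, where
the gauge $\gamma_G$ is positively homogeneous of degree one, and is
smooth and positive away from the origin. It is \emph{admissible} if
$A\in\Gamma_{\ell+1}$ everywhere on $\partial G$. For a compact set
$S\subset\R^{D+1}$, put
$$
 V^*(S)=\inf\{V_J(G):G\text{ admissible},\ S\subset G\}.
$$
\end{definition}

Here $V_J(G)=|S^\ell|^{-1}\int_{\partial G}\sigma_\ell$. The functional
$V^*$ is monotone, homogeneous of degree $J$, and invariant under
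$O(D+1)$. It is upper semicontinuous for Hausdorff convergence, since a
slight dilate of $G$ contains a neighborhood of $G$. In terms of the
radial function $\rho=1/\gamma_G$ on $S^D$,
\begin{equation}\label{eq:polar}
 h\,d\mu=\rho^{D+1}\,d\theta.
\end{equation}

\subsection{A prescribed curvature equation}

We need the following existence theorem.

\begin{theorem}[Caffarelli--Nirenberg--Spruck \cite{CNS4}]\label{thm:CNS}
Let $2\le m\le D$ and $0<r_1<1<r_2$. Let $\psi$ be smooth and positive
on $\{r_1\le|\xi|\le r_2\}\subset\R^{D+1}$. Suppose that
$|\xi|^m\psi(\xi)$ is nonincreasing along rays, is at least $\binom Dm$
for $|\xi|=r_1$, and is at most $\binom Dm$ for $|\xi|=r_2$. Then there
is a star body whose boundary lies in this annulus and satisfies
$A\in\Gamma_m$ and $\sigma_m(A)=\psi$.
\end{theorem}

A \emph{weight of order $q$} is a smooth positive function $w$ on
$\R^{D+1}\setminus\{0\}$ that is homogeneous of degree $-q$, where
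$q>D+1$. For a star body $G$, define
$$
 \cE(G,w)=\int_{\partial G}\sigma_\ell\,d\mu
  +(\ell+1)\int_{\R^{D+1}\setminus G}w\,d\xi.
$$
Its first variation is
$(\ell+1)\int_{\partial G}(\sigma_{\ell+1}-w)\varphi\,d\mu$.

\begin{lemma}\label{lem:solution}
For each weight $w$ there is a unique admissible body $G_w$ with
$\sigma_{\ell+1}=w$ on $\partial G_w$. It has the following properties.
\begin{enumerate}
\item It contains every star body $O$ with $\sigma_{\ell+1}^+\le w$ on
$\partial O$.
\item The second variation of $\cE(\cdot,w)$ at $G_w$ is nonnegative,
and $G_w$ varies smoothly along smooth finite-dimensional families of
weights of a fixed order.
\item The number $\cE(w):=\cE(G_w,w)$ satisfies
\begin{equation}\label{eq:energy}
 \cE(w)=\Bigl(1+\frac J{q-D-1}\Bigr)\int_{\partial G_w}\sigma_\ell\,d\mu.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $q>\ell+1$, Theorem~\ref{thm:CNS} applies to $w$ on a large
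annulus. Let $G$ be a solution, let $O$ be as in (1), and let $s$ be
the largest number with $sO\subset G$. At a common boundary point $\xi$
we have $A_{sO}\ge A_G$, so $A_{sO}\in\Gamma_{\ell+1}$ and
$$
 w(\xi)\le\sigma_{\ell+1}(A_{sO})
 \le s^{-\ell-1}w(\xi/s)=s^{q-\ell-1}w(\xi).
$$
Hence $s\ge1$. This proves (1) and uniqueness.

By \eqref{eq:variation}, the linearization of $\sigma_{\ell+1}-w$ at
$G_w$ is the self-adjoint elliptic operator
$$
 \cL\varphi=-\operatorname{div}(P_\ell\nabla\varphi)
  -\bigl(\tr(P_\ell A^2)+\partial_\nu w\bigr)\varphi.
$$
Differentiating along dilations gives $\cL h=(q-\ell-1)w>0$. Since
$h>0$, pairing with a first eigenfunction shows that the first
eigenvalue of $\cL$ is positive. The second variation is
$(\ell+1)\int\varphi\cL\varphi\ge0$. The implicit function theorem and
uniqueness give the smooth dependence.

Finally, radial integration and \eqref{eq:polar} give
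$$
 \int_{\R^{D+1}\setminus G}w\,d\xi
 =\frac1{q-D-1}\int_{\partial G}wh\,d\mu.
$$
Now \eqref{eq:energy} follows from \eqref{eq:minkowski}.
\end{proof}

Call a diffeomorphism $\Phi$ of $\R^{D+1}\setminus\{0\}$
\emph{homogeneous} if it commutes with positive dilations, and put
$\Phi(0)=0$. Such a map sends star bodies to star bodies. It acts on
weights as on densities,
$$
 \Phi_*w=(w\circ\Phi^{-1})\,|\det D\Phi^{-1}|,
$$
and preserves their order.

\begin{lemma}[Penalization]\label{lem:penalty}
Let $O$ be a star body and $\eta>0$. There are weights $w_q$ of order
$q$ such that
\begin{align}
 \limsup_{q\to\infty}\cE(w_q)
 &\le\frac{\ell+1}J\int_{\partial O}\sigma_{\ell+1}^+h\,d\mu+\eta,
 \label{eq:upper}\\
 \liminf_{q\to\infty}\cE(\Phi_*w_q)&\ge|S^\ell|\,V^*(\Phi O)
 \label{eq:lower}
\end{align}
for every homogeneous diffeomorphism $\Phi$. If $O$ is admissible, the
right side of \eqref{eq:upper} equals $|S^\ell|V_J(O)+\eta$.
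\end{lemma}

\begin{proof}
Choose a smooth function $b$, homogeneous of degree zero, with
$b>\sigma_{\ell+1}^+$ on $\partial O$. Put $w_q=b\gamma_O^{-q}$. By
Lemma~\ref{lem:solution}, $G=G_{w_q}$ contains $O$. Since $q>D+1$,
$$
 \int_{\partial G}\sigma_{\ell+1}h\,d\mu
 =\int_{S^D}b\,\rho_O^q\,\rho_G^{D+1-q}\,d\theta
 \le\int_{S^D}b\,\rho_O^{D+1}\,d\theta=\int_{\partial O}bh\,d\mu.
$$
If $b$ is uniformly close to $\sigma_{\ell+1}^+$, then
\eqref{eq:minkowski} and \eqref{eq:energy} give \eqref{eq:upper}. The
last assertion of the lemma is \eqref{eq:minkowski}.

With $O'=\Phi O$ we have $\Phi_*w_q=b'\gamma_{O'}^{-q}$, where $b'>0$
is homogeneous of degree zero and independent of $q$. Fix $s<1$. On
$\partial(sO')$ this weight equals $b's^{-q}$, which exceeds
$\sigma_{\ell+1}^+$ for large $q$. The corresponding solution then
contains $sO'$, and $\cE(\Phi_*w_q)\ge|S^\ell|s^JV^*(O')$. Let
$q\to\infty$ and then $s\to1$.
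\end{proof}

Taking $\Phi=\Id$ gives an enclosure of any star body.

\begin{corollary}\label{cor:enclosure}
Every star body $O$ satisfies
$$
 J|S^\ell|\,V^*(O)\le(\ell+1)\int_{\partial O}\sigma_{\ell+1}^+h\,d\mu.
$$
\end{corollary}

\subsection{Contracting flows}

\begin{proposition}\label{prop:flow}
Let $Z_t$, $t_0\le t\le t_1$, be a smooth family of vector fields on
$\R^{D+1}\setminus\{0\}$, homogeneous of degree one, with flow $\Phi_t$
and $\Phi_{t_0}=\Id$. Suppose that $\langle DZ_tv,v\rangle\le a|v|^2$
for a constant $a\ge0$. Then every compact set $S$ satisfies
$$
 V^*(\Phi_{t_1}S)\le e^{Ja(t_1-t_0)}V^*(S).
$$
\end{proposition}

\begin{proof}
Let $O\supset S$ be admissible, and take $w_q$ from
Lemma~\ref{lem:penalty}. Put $w^t=(\Phi_t)_*w_q$ and $G_t=G_{w^t}$.
Because $G_t$ is critical for $\cE(\cdot,w^t)$, the derivative of
$\cE(w^t)$ can be computed along any smooth family of star bodies
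through $G_t$. Thus
$$
 \frac d{dt}\cE(w^t)
 =\frac d{d\tau}\Big|_{\tau=t}\cE(\Phi_\tau\Phi_t^{-1}G_t,w^\tau).
$$
In this family the body and the weight are transported together, so the
second term of $\cE$ is constant. By \eqref{eq:variation},
\eqref{eq:stress} and $P_\ell>0$,
$$
 \frac d{dt}\cE(w^t)=\int_{\partial G_t}\langle P_\ell,DZ_t\rangle\,d\mu
 \le aJ\int_{\partial G_t}\sigma_\ell\,d\mu\le aJ\,\cE(w^t).
$$
Integrate in $t$, and let $q\to\infty$ and $\eta\to0$. This gives
$V^*(\Phi_{t_1}O)\le e^{Ja(t_1-t_0)}V_J(O)$. Now take the infimum over
$O$.
\end{proof}

\section{Projections of admissible bodies}\label{sec:projections}

\subsection{A single projection}

Let $E\subset\R^{D+1}$ be a linear subspace of dimension $J$, with
orthogonal projection $\pi_E$. Write $\xi=(y,z)\in E\times E^\perp$.

\begin{lemma}[Sections]\label{lem:section}
If $G$ is admissible, then $V_J(G)\ge\Vol_J(G\cap E)$.
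\end{lemma}

\begin{proof}
We first show that every ellipsoid $Q$ centered at the origin satisfies
\begin{equation}\label{eq:dual}
 J\int_{\partial G}\sigma_\ell\,d\mu
 \ge(\ell+1)\int_{\partial Q}\gamma_G^{-J}\sigma_{\ell+1}h\,d\mu.
\end{equation}
On $\partial G$ we have
$$
 D^2(\gamma_G^p)
 =p\bigl(D^2\gamma_G+(p-1)|\nabla\gamma_G|^2\,\nu\otimes\nu\bigr),
 \qquad D^2\gamma_G|_{\nu^\perp}=|\nabla\gamma_G|A.
$$
Since
$\sigma_i(B+t\,\nu\otimes\nu)=\sigma_i(B)+t\sigma_{i-1}(B|_{\nu^\perp})$,
this Hessian lies in $\Gamma_{\ell+2}$ for all large $p$. By
homogeneity the same holds at every nonzero point. For $s>0$, let $G_s$
be the star body with gauge
$$
 \gamma_s=(\gamma_G^p+s^{-p}\gamma_Q^p)^{1/p}.
$$
As $\gamma_Q^p$ is convex, $D^2(\gamma_s^p)\in\Gamma_{\ell+2}$.
Restricting to tangent hyperplanes shows that $G_s$ is admissible. The
bodies $G_s$ increase with $s$ and converge smoothly to $G$ as
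$s\to\infty$.

Parametrize $\partial G_s$ by $\xi\mapsto t\xi$, where
$\xi\in\partial Q$ and $t=1/\gamma_s(\xi)$. Integrating
\eqref{eq:variation} in $s$, and using \eqref{eq:polar} and
$\int_{\partial G_s}\sigma_\ell>0$, we obtain
$$
 \int_{\partial G}\sigma_\ell\,d\mu
 \ge(\ell+1)\int_0^\infty\!\!\int_{\partial Q}
  \sigma_{\ell+1}(A_{G_s})\,t^D\,\partial_st\;h\,d\mu\,ds.
$$
The integrand is nonnegative. On the open set where
$s\gamma_G<\gamma_Q$, the function $\gamma_s$ converges locally
smoothly in $(s,\xi)$ to $\gamma_Q/s$ as $p\to\infty$. There the
integrand tends to $s^{J-1}\sigma_{\ell+1}(A_Q)h$. Fatou's lemma gives
\eqref{eq:dual}.

Now take $Q_r=\{|y|^2+|z|^2/r^2\le1\}$, and consider the measure
$$
 m_r=\frac{\ell+1}{J|S^\ell|}\,\sigma_{\ell+1}h\,d\mu
 \qquad\text{on }\partial Q_r.
$$
Its mass is $V_J(Q_r)$, which tends to the volume $|B^J|$ of the unit
ball of $E$ as $r\to0$. A weak subsequential limit $m$ is supported in
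that ball and is invariant under $O(E)$. Let $\psi$ be the minimum of
$\gamma_G^{-J}$ and the constant $\max_{S^D}\rho_G^J$. It is continuous
on $\R^{D+1}$, and $\psi(t\theta)\ge\rho_G(\theta)^J$ for $0\le t\le1$
and $\theta\in S^D$. Hence \eqref{eq:dual} gives
$$
 V_J(G)\ge\int\psi\,dm
 \ge\frac{|B^J|}{|S^{J-1}|}\int_{S^D\cap E}\rho_G^J\,d\theta
 =\Vol_J(G\cap E).\qedhere
$$
\end{proof}

\begin{lemma}[Projections]\label{lem:shadow}
Every star body $O$ satisfies $V^*(O)\ge\Vol_J(\pi_EO)$.
\end{lemma}

\begin{proof}
The set $\pi_EO$ is star-shaped. Its radial function is continuous,
because $O$ is compact and $sO\subset\inte O$ for $s<1$. Given
$\eta>0$, we can therefore choose finitely many disjoint compact sets
$C_i\subset S^D\cap E$, numbers $t_i>0$ and points $z_i\in E^\perp$
with two properties: $(t_i\theta,z_i)\in O$ for all $\theta\in C_i$,
and the set
$$
 Y=\bigcup_i\{t\theta:\theta\in C_i,\ 0\le t\le t_i\}
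$$
has volume at least $\Vol_J(\pi_EO)-\eta$. Let
$g:E\setminus\{0\}\to E^\perp$ be smooth and homogeneous of degree one,
with $g=z_i/t_i$ on $C_i$. Then $O$ contains the graph of $g$ over $Y$.

The map $(y,z)\mapsto(y,\delta z)$, $0<\delta<1$, is a flow of the
field $(0,-z)$, so it does not increase $V^*$. Follow it by the
time-one flow of
$$
 Z=\bigl(0,-\delta\chi(|z|/|y|)\,g(y)\bigr),
$$
where $\chi$ is a smooth cutoff with values in $[0,1]$, equal to one on
$[0,1]$ and to zero on $[2,\infty)$. This field is smooth away from the
origin, and $|DZ|\le C\delta$. For small $\delta$ its flow takes
$(y,\delta g(y))$ to $(y,0)$. Lemma~\ref{lem:section} and
Proposition~\ref{prop:flow} give
$$
 \Vol_J(Y)\le V^*(Y)\le e^{CJ\delta}V^*(O).
$$
Let $\delta\to0$ and then $\eta\to0$.
\end{proof}

\subsection{The mean projection}

Averaging Lemma~\ref{lem:shadow} over $E$ loses a constant, since that
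lemma is sharp on flat bodies. We therefore first flatten the body by a
random linear map. The argument is modeled on the Poisson
representation of harmonic functions on a Lie group \cite{Furstenberg},
but does not use that theory.

\begin{proposition}\label{prop:mean}
Every compact set $S\subset\R^{D+1}$ satisfies $W_J(S)\le V^*(S)$.
\end{proposition}

\begin{proof}
It suffices to prove $W_J(O)\le V_J(O)$ for an admissible body $O$.

\smallskip\noindent\emph{1. Averages over rotations.}
Let $1\le i\le D$. For a compact smooth domain $G$, the numbers
$W_i(G)$ and $V_i(G)$ are integrals over the affine planes $P$ of
codimension $i$, with respect to the motion invariant measure. The
integrands are, respectively, the indicator of $G\cap P\ne\varnothing$
and the Euler characteristic of $G\cap P$ \cite[Section~6]{Federer}.
Let $T\in GL(D+1)$. The images of this measure under the maps
$(TR)^{-1}$, averaged over $R\in O(D+1)$, form another motion invariant
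measure. Hence there is a number $m_i(T)$ such that
\begin{equation}\label{eq:average}
\begin{aligned}
 \int W_i(TRG)\,dR&=m_i(T)W_i(G),\\
 \int V_i(TRG)\,dR&=m_i(T)V_i(G).
\end{aligned}
\end{equation}
Taking $G$ to be a ball gives $m_i(T)=\int|{\wedge^i}T^\top e|\,de$,
where $de$ is the invariant probability measure on unit simple
$i$-vectors. If $s_1\ge\cdots\ge s_{D+1}$ are the singular values of
$T$, then
\begin{equation}\label{eq:singular}
 C^{-1}s_1\cdots s_i\le m_i(T)\le s_1\cdots s_i.
\end{equation}

\smallskip\noindent\emph{2. The diffusion.}
Let $T_t$ solve the It\^o equation $dT_t=d\beta_t\,T_t$, $T_0=\Id$,
where the entries of the matrix $\beta_t$ are independent Brownian
motions. This process stays in $GL(D+1)$, its law is invariant under
conjugation by $O(D+1)$, and $\sup_{s\le t}|T_s|$ has finite moments of
all orders. Its generator is
$$
 \mathcal Du(T)=\frac12\sum_{a,b}
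 \frac{\partial^2}{\partial\Theta_{ab}^2}\Big|_{\Theta=0}
 u\bigl((\Id+\Theta)T\bigr).
$$
Let $e$ be the product of the first $i$ coordinate vectors, and write
the first $i$ rows of $\Theta$ as $(\Theta',\Theta'')$ with $\Theta'$
square. Then
$$
 |{\wedge^i}(\Id+\Theta)^\top e|
 =\det(\Id+\Theta')+\tfrac12|\Theta''|^2+O(|\Theta|^3).
$$
The determinant is affine in each entry, and the Laplacian in $\Theta$
is invariant under orthogonal conjugation. Therefore
$$
 \mathcal Dm_i(\Id)=\lambda_i:=\tfrac12\,i(D+1-i).
$$
The same invariance and \eqref{eq:average} show that the smooth
function $T\mapsto V_i(TG)$ is an eigenfunction of $\mathcal D$ with
eigenvalue $\lambda_i$. This applies in particular to $m_i$. By It\^o's
formula, \eqref{eq:singular} and \eqref{eq:average},
\begin{equation}\label{eq:expectations}
 \E\,m_i(T_t)=e^{\lambda_it},\qquad
 \E\,W_J(T_tO)=e^{\lambda_Jt}W_J(O).
\end{equation}

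\smallskip\noindent\emph{3. A supermartingale.}
Take $w=w_q$ from Lemma~\ref{lem:penalty}, and put $u(T)=\cE(T_*w)$.
This is a smooth positive function. Fix $T$ and $\Theta$, and let
$G=G_{T_*w}$. For small $\tau$ and star bodies $G'$, define
$$
 \mathcal F(\tau,G')
 =\cE\bigl((\Id+\tau\Theta)G',((\Id+\tau\Theta)T)_*w\bigr).
$$
Only the curvature term depends on $\tau$. The function
$\mathcal F(\tau,\cdot)$ has a critical point depending smoothly on
$\tau$, equal to $G$ at $\tau=0$, with critical value
$u((\Id+\tau\Theta)T)$. Let $\varphi$ be its normal speed at $\tau=0$.
Differentiating the critical value twice and the critical point
equation once gives
$$
 \frac{d^2}{d\tau^2}\Big|_{0}u\bigl((\Id+\tau\Theta)T\bigr)
 =\partial_\tau^2\mathcal F(0,G)
  -(\ell+1)\int_{\partial G}\varphi\cL\varphi\,d\mu
 \le\partial_\tau^2\mathcal F(0,G).
$$
Sum over the matrix units $\Theta$ and use Step~2. We obtain
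$$
 \mathcal Du(T)\le\lambda_J\int_{\partial G}\sigma_\ell\,d\mu
 \le\lambda_Ju(T).
$$
Thus $e^{-\lambda_Jt}u(T_t)$ is a positive local supermartingale, and
$\E\,u(T_t)\le e^{\lambda_Jt}\cE(w_q)$. Let $q\to\infty$ and then
$\eta\to0$. Fatou's lemma and Lemma~\ref{lem:penalty} give
\begin{equation}\label{eq:super}
 \E\,V^*(T_tO)\le e^{\lambda_Jt}V_J(O).
\end{equation}

\smallskip\noindent\emph{4. Nearly flat images.}
For a nonzero simple $J$-vector $\omega$ spanning the plane $[\omega]$,
put $v(\omega)=|\omega|\Vol_J(\pi_{[\omega]}O)$, and put $v(0)=0$. This
function is continuous, since a small rotation of $O$ lies between two
nearby dilates of $O$. We have
$\Vol_J(\pi_{[e]}TO)=v({\wedge^J}T^\top e)$ for unit $e$, and hence
$$
 W_J(TO)=c\int v({\wedge^J}T^\top e)\,de,\qquad
 c\int|\langle e,e_0\rangle|\,de=1.
$$
Here $e_0$ is the product of the first $J$ coordinate vectors, and the
second identity is the normalization on the unit $J$-cube.

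Up to an orthogonal factor on the left,
$T=\operatorname{diag}(s_1,\ldots,s_{D+1})R$ with $R\in O(D+1)$. Put
$\Pi=s_1\cdots s_J$. If $s_J\ge Ks_{J+1}$, then
$$
 \bigl|\Pi^{-1}{\wedge^J}T^\top e
  -\langle e,e_0\rangle\,{\wedge^J}R^\top e_0\bigr|\le K^{-1}.
$$
Fix $\eps>0$. For $K$ large, uniform continuity of $v$ on bounded sets
and Lemma~\ref{lem:shadow} give
$$
 W_J(TO)\le\Vol_J(\pi_{[e_0]}TO)+\eps\Pi\le V^*(TO)+\eps\Pi.
$$
If instead $s_J<Ks_{J+1}$, then
$\Pi^2\le K(s_1\cdots s_{J-1})(s_1\cdots s_{J+1})$, while
$W_J(TO)\le C\Pi$. By \eqref{eq:singular}, every $T$ therefore
satisfies
\begin{equation}\label{eq:flat}
 W_J(TO)\le V^*(TO)+C\eps\,m_J(T)
  +C\sqrt{K\,m_{J-1}(T)\,m_{J+1}(T)},
\end{equation}
where $C$ depends only on $D$ and $O$.

\smallskip\noindent\emph{5. The long time limit.}
Put $T=T_t$ in \eqref{eq:flat} and take expectations. Since
$\lambda_{J-1}+\lambda_{J+1}=2\lambda_J-1$, the Cauchy--Schwarz
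inequality, \eqref{eq:expectations} and \eqref{eq:super} yield
$$
 W_J(O)\le V_J(O)+C\eps+C\sqrt K\,e^{-t/2}.
$$
Let $t\to\infty$ and then $\eps\to0$.
\end{proof}

\section{Proof of the comparison theorem}\label{sec:cones}

For $X\subset\R^D$ and $\eps>0$, define the thin cone
$$
 C_\eps X=\{s(\eps x,1):x\in X,\ 0\le s\le1\}\subset\R^{D+1}.
$$
The next two lemmas transfer both sides of
Proposition~\ref{prop:mean} from the cone to its base.

\begin{lemma}\label{lem:cone-upper}
Every compact smooth domain $\Omega\subset\R^D$ satisfies
$$
 \limsup_{\eps\to0}J\eps^{-j}V^*(C_\eps\Omega)\le V_j^+(\Omega).
$$
\end{lemma}

\begin{proof}
Let $\Omega_\eps\subset S^D$ be the radial projection of
$\eps\Omega\times\{1\}$. Let $s$ be the signed spherical distance to
its boundary, positive outside, and let
$\tilde\kappa_1,\ldots,\tilde\kappa_{D-1}$ be the principal curvatures
of the level sets of $s$. If $\kappa_i$ are the principal curvatures of
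$\partial\Omega$, then on $\partial\Omega_\eps$ we have, uniformly,
\begin{equation}\label{eq:small-domain}
 \tilde\kappa_i=\eps^{-1}(\kappa_i+o(1)),\qquad
 d\mu_{\partial\Omega_\eps}=\eps^{D-1}(1+o(1))\,d\mu_{\partial\Omega}.
\end{equation}

Fix $\eps$ and let $\delta>0$ be small. Choose a smooth nondecreasing
function $\phi$ with $\phi=0$ on $(-\infty,0]$ and $\phi=1/\delta$ on
$[\delta,\infty)$, such that $\phi'$ first increases and then
decreases. Let $O_\delta$ be the star body with radial function
$\rho=e^{-\phi(s)}$. Then
$C_\eps\Omega\subset(1+O(\eps^2))O_\delta$.

On the collar $0<s<\delta$, put $\alpha=\arctan\phi'$. The normal of
$\partial O_\delta$ is $\nu=\cos\alpha\,\theta+\sin\alpha\,\partial_s$.
Differentiating it gives the principal curvatures
$$
 \frac{(1+\alpha')\cos\alpha}\rho,\quad
 \frac{\zeta_1}\rho,\ \ldots,\ \frac{\zeta_{D-1}}\rho,
 \qquad \zeta_i=\cos\alpha+\tilde\kappa_i\sin\alpha.
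$$
If these lie in $\Gamma_{\ell+1}$, then $\zeta\in\Gamma_\ell$. Using
\eqref{eq:polar} and $\rho\le1$, we obtain on the collar
$$
 \sigma_{\ell+1}^+h\,d\mu
 \le\bigl(\max\{\alpha',0\}\cos\alpha\;\sigma_\ell^+(\zeta)
  +C(\eps)\bigr)\,d\theta,
$$
with $C(\eps)$ independent of $\delta$. Off the collar,
$\partial O_\delta$ consists of spherical pieces, which contribute
$O(\eps^D)+O(e^{-J/\delta})$. The angle $\alpha$ increases only once,
within $[0,\pi/2)$. Therefore
\begin{align*}
 \limsup_{\delta\to0}\int_{\partial O_\delta}\sigma_{\ell+1}^+h\,d\mu
 &\le\int_{\partial\Omega_\eps}\int_0^{\pi/2}
   \sigma_\ell^+(\zeta)\cos\alpha\,d\alpha\,d\mu+O(\eps^D)\\
 &=\frac{\eps^j}{\ell+1}
   \Bigl(\int_{\partial\Omega}\sigma_\ell^+\,d\mu+o(1)\Bigr).
\end{align*}
The last equality uses \eqref{eq:small-domain} and the continuity and
homogeneity of $\sigma_\ell^+$. Apply Corollary~\ref{cor:enclosure}.
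\end{proof}

\begin{lemma}\label{lem:cone-lower}
Every bounded open set $U\subset\R^D$ satisfies
$$
 \liminf_{\eps\to0}J\eps^{-j}W_J(C_\eps U)\ge W_j(U).
$$
\end{lemma}

\begin{proof}
Write a Gaussian $J\times(D+1)$ matrix as $(\Xi,g)$, with last column
$g$, and let $\pi$ be the orthogonal projection of $\R^J$ onto
$g^\perp$. Almost surely $\Xi U$ is open. Stretch the image of
$C_\eps U$ by the factor $1/\eps$ along $g^\perp$. This multiplies its
volume by $\eps^{-j}$ and produces the set
$$
 \{s(g+\eps(y-\pi y)+\pi y):y\in\Xi U,\ 0\le s\le1\}.
$$
Let $y_0=bg+\pi y_0\in\Xi U$ and $0<s_0<1$. For small $\eps$ this set
contains $s_0(g+\pi y_0)$: take $s=s_0/(1+\eps b)$ and
$y=bg+(1+\eps b)\pi y_0$. The lower limit of its volume is thus at
least $|g|\Vol_j(\pi\Xi U)/J$. Given $g$, the map $\pi\Xi$ is a
standard Gaussian map into $g^\perp$. Since
$\E|\det\Xi_J|=\E|g|\;\E|\det\Xi_j|$, Fatou's lemma gives the
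assertion.
\end{proof}

\begin{proposition}\label{prop:base}
Let $Y_t$, $t_0\le t\le t_1$, be a smooth family of vector fields on
$\R^D$ that agree with linear fields outside a fixed compact set. Let
$\Psi_t$ be their flow, with $\Psi_{t_0}=\Id$. If
$\langle DY_tv,v\rangle\le a|v|^2$ with $a\ge0$, then every compact
smooth domain $\Omega$ satisfies
$$
 W_j(\Psi_{t_1}(\inte\Omega))\le e^{Ja(t_1-t_0)}V_j^+(\Omega).
$$
\end{proposition}

\begin{proof}
Write $Y_t=L_t+Y_t^0$, with $L_t$ linear and $Y_t^0$ compactly
supported. For $(\xi',z)\in\R^D\times\R$, put
$$
 Z_t(\xi',z)=\bigl(L_t\xi'+\eps z\,Y_t^0(\xi'/(\eps z)),\,0\bigr),
$$
where the term containing $Y_t^0$ is zero for $z\le0$. This field is
homogeneous and smooth away from the origin. Its flow takes
$C_\eps\Omega$ to $C_\eps\Psi_t(\Omega)$. Its derivative in $\xi'$ is a
value of $DY_t$, and its derivative in $z$ is bounded by $C\eps$.
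Propositions~\ref{prop:mean} and~\ref{prop:flow} give
$$
 W_J\bigl(C_\eps\Psi_{t_1}(\Omega)\bigr)
 \le e^{J(a+C\eps)(t_1-t_0)}V^*(C_\eps\Omega).
$$
Multiply by $J\eps^{-j}$ and apply Lemmas~\ref{lem:cone-upper}
and~\ref{lem:cone-lower}.
\end{proof}

It remains to realize a short map by a flow. The curves
$t\mapsto(x\cos t,f(x)\sin t)$ form the familiar continuous contraction
in a larger space \cite{Alexander,BC}. We extend a variant of this
motion to the whole space.

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Put $D=N+d$ and $\ell=D-1-j$, so that $1\le\ell\le D-2$. Choose $r>0$
with $X\times B_r\subset\inte\Omega$, and fix $0<\tau<\pi/2$. Set $f=0$
outside a sufficiently large ball, extend by Kirszbraun's theorem, and
mollify. This gives a smooth compactly supported short map
$\tilde f:\R^N\to\R^d$ with $|\tilde f-f|\le\frac12r\sin\tau$ on $X$.

For $\tau\le t<\pi/2$, put $c_t=\cos t/\cos\tau$ and
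$$
 Y_t(x,y)=\bigl(-x\tan t,\
  2c_t\,\chi(|y|/R)\,\tilde f(x/c_t)-y\cot t\bigr),
$$
where $\chi$ is the cutoff of Lemma~\ref{lem:shadow}. For a unit vector
$v=(v_1,v_2)$,
$$
 \langle DY_tv,v\rangle
 \le-|v_1|^2\tan t-|v_2|^2\cot t+2|v_1||v_2|+\frac CR\le\frac CR.
$$
For large $R$ the cutoff does not affect trajectories starting in
$\Omega$ at time $\tau$, and on $\Omega$ the flow is
$$
 \Psi_t(x,y)=\Bigl(c_tx,\ b_t\tilde f(x)+\frac{\sin\tau}{\sin t}\,y\Bigr),
 \qquad b_t=\frac{\sin^2t-\sin^2\tau}{\sin t\cos\tau}.
$$
Apply Proposition~\ref{prop:base} and let $R\to\infty$. We obtain
\begin{equation}\label{eq:along-flow}
 W_j(\Psi_t(\inte\Omega))\le V_j^+(\Omega),\qquad\tau\le t<\pi/2.
\end{equation}

As $t\to\pi/2$, we have $c_t\to0$ and $b_t\to\cos\tau$. Write a
Gaussian $j\times D$ matrix as $\Xi=(\Xi',\Xi'')$. Since $d\ge j$, the
block $\Xi''$ almost surely has a right inverse $B$. For $x\in X$, put
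$$
 y=\frac{\sin t}{\sin\tau}
  \bigl(f(x)\cos\tau-b_t\tilde f(x)-c_tB\Xi'x\bigr).
$$
Then $\Xi\Psi_t(x,y)=\Xi''f(x)\cos\tau$. Moreover $|y|<r$ for all
$x\in X$ once $t$ is close enough to $\pi/2$, depending on $\Xi$. For
such $t$, the set $\Xi\Psi_t(\inte\Omega)$ contains
$\Xi''f(X)\cos\tau$. Fatou's lemma and \eqref{eq:along-flow} give
$$
 (\cos\tau)^j\,W_j(f(X))\le V_j^+(\Omega).
$$
Let $\tau\to0$.
\end{proof}

\section{Intrinsic volumes and curvature integrals}\label{sec:applications}

The target $\R^d$ can be enlarged without changing $W_j(f(X))$, so the
dimension restrictions in Theorem~\ref{thm:comparison} can always be
met.

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
Choose smooth convex bodies $\Omega_i\subset\R^{N+d}$ that contain
$K\times\{0\}$ in their interiors and converge to it. Then
$V_j^+(\Omega_i)=V_j(\Omega_i)\to V_j(K)$, and
Theorem~\ref{thm:comparison} gives $W_j(f(K))\le V_j(K)$. If
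$L\subset f(K)$ is convex, then $V_j(L)=W_j(L)\le W_j(f(K))$.
\end{proof}

Steiner's formula now gives the Kneser--Poulsen inequality for pairs of
convex sets. The case of a linear map is in \cite{PP,AALMZ}.

\begin{corollary}
Let $K,L\subset\R^N$ be compact convex sets, and suppose that $L$ lies
in the image of $K$ under a short map. Then
$\Vol_N(L+B_r)\le\Vol_N(K+B_r)$ for all $r>0$.
\end{corollary}

For an immersion of arbitrary codimension, let $A_\omega$ be the shape
operator in the normal direction $\omega$, and let $g$ be a standard
Gaussian vector in the normal space. The following inequality is an
analogue, for the intermediate curvatures, of the theorem of Chern and
Lashof \cite{ChernLashof}.

\begin{theorem}\label{thm:codim}
Let $F:M^n\to\R^N$ be an immersion of a closed manifold, let
$1\le k\le n-1$, and let $f:F(M)\to\R^d$ be short. Then
\begin{equation}\label{eq:codim}
 W_{n-k}\bigl(f(F(M))\bigr)
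 \le(2\pi)^{-k/2}\int_M\E\,\sigma_k^+(A_g)\,d\mu.
\end{equation}
\end{theorem}

\begin{proof}
The right side is unchanged when $\R^N$ is enlarged, and it is
continuous in the $C^2$ topology. Let $\iota$ be an embedding of $M$ in
a Euclidean space. Replace $F$ by $(F,\delta\iota)$ with $\delta$
small, and compose $f$ with the projection to the first factor. The
image of $f$ is unchanged, so we may assume that $F$ is an embedding.

Regard $F(M)$ as a submanifold of codimension $c$ in $\R^{N+d}$, and
let $\Omega_r$ be its tube of small radius $r$. The boundary of the
tube is parametrized by the unit normal bundle, with area element
$r^{c-1}(1+O(r))\,d\omega\,d\mu$. Its principal curvatures are $1/r$,
taken $c-1$ times, and the eigenvalues of
$A'=A_\omega(\Id+rA_\omega)^{-1}$. For $j=n-k$ the relevant order is
$\ell=c-1+k$. Where the curvatures of the tube lie in $\Gamma_\ell$, we
have $A'\in\Gamma_k$ and $\sigma_\ell=r^{1-c}(\sigma_k(A')+O(r))$.
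Hence
$$
 \limsup_{r\to0}V_{n-k}^+(\Omega_r)
 \le\frac1{|S^{c-1+k}|}\int_M\int_{S^{c-1}}
  \sigma_k^+(A_\omega)\,d\omega\,d\mu.
$$
Since $\sigma_k^+$ is homogeneous of degree $k$, polar coordinates give
\begin{equation}\label{eq:gaussian}
 \frac1{|S^{c-1+k}|}\int_{S^{c-1}}\sigma_k^+(A_\omega)\,d\omega
 =(2\pi)^{-k/2}\,\E\,\sigma_k^+(A_g).
\end{equation}
Apply Theorem~\ref{thm:comparison} to $\Omega_r$ and let $r\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kubota}]
By \eqref{eq:gaussian} with $c=1$, the right side of \eqref{eq:codim}
for a hypersurface is
$$
 \frac1{|S^k|}\int_M\bigl(\sigma_k^+(A)+\sigma_k^+(-A)\bigr)\,d\mu.
$$
If the immersion is $k$-convex, then $A$ lies in the closure of
$\Gamma_k$. Thus $\sigma_k^+(A)=\sigma_k(A)$ and $\sigma_k^+(-A)=0$.
\end{proof}

For an arbitrary hypersurface and $k=2$, the last integrand is
$\frac12\max\{\Scal,0\}$, which gives the scalar curvature inequality
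of the introduction. If a convex body $K$ does not meet the unbounded
component of $\R^{n+1}\setminus F(M)$, then every line through $K$
meets $F(M)$. Hence $W_{n-k}(F(M))\ge V_{n-k}(K)$, which gives the
stated monotonicity under enclosure.

\begin{remark}
For $j\ge2$ one cannot replace $f(K)$ by its convex hull in
Theorem~\ref{thm:contraction}: a segment has $V_j=0$ and can be bent so
that its convex hull has dimension $j$. Nor is $W_j$ monotone under
short maps of arbitrary compact sets. The four-corner Cantor set in the
plane has $W_1=0$, although one of its orthogonal projections is an
interval.
\end{remark}

\end{document}
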